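\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\sE}{\mathsf E}
\newcommand{\sT}{\mathsf T}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\bL}{\mathbf L}
\newcommand{\bT}{\mathbf T}
\newcommand{\bU}{\mathbf U}
\newcommand{\bY}{\mathbf Y}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
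\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\IBr}{IBr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ten}{Ten}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\proofstep}[1]{\par\addvspace{\medskipamount}\noindent\textbf{#1}\par\nobreak\smallskip\noindent\ignorespaces}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=2em,itemsep=2pt,topsep=4pt}
\title{Source algebras of blocks\\with one simple module}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show that a block of a finite group with one isomorphism class of simple modules is splendidly Morita equivalent to a block of a finite solvable group, so that the two blocks have the same source algebras. This strengthens the Morita equivalence obtained by Zhang and Zhou. The main step is to prove that the simple module has an endopermutation source of finite order in the Dade group, as had been conjectured for nilpotent blocks. Puig's finiteness conjecture follows for all blocks with one simple module.
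\end{abstract}

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p$, and let $\cO$ be either $k$ or a complete discrete valuation ring of characteristic zero with residue field $k$. The number of simple modules of a block $b$ is denoted by $l(b)$. The first examples with $l(b)=1$ are the nilpotent blocks. Their source algebras have the form $\End_\cO(V)\otimes\cO P$, where $P$ is a defect group and $V$ is an endopermutation module \cite{Puig88}.

Zhang and Zhou \cite[Theorem~1.1]{ZZ} proved that every block with $l(b)=1$ is Morita equivalent to a block of a solvable group, confirming a conjecture of Kessar and Linckelmann. Their theorem does not assert that defect groups, fusion systems or sources are preserved. For abelian defect groups, an equivalence with endopermutation source was found in \cite[Theorem~1.1]{JZZ}. We prove that the equivalence can always be chosen \emph{splendid}, that is, induced by a $p$-permutation bimodule.

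\begin{theorem}\label{thm:main}
Let $G$ be a finite group and $b$ a block of $\cO G$ with $l(b)=1$. Then $\cO Gb$ is splendidly Morita equivalent to a block algebra of a finite solvable group. In particular, the two blocks have a common defect group $P$, the same fusion system, and source algebras that are isomorphic as interior $P$-algebras.
\end{theorem}

For nilpotent blocks the Morita equivalence class is that of $\cO P$, but Theorem~\ref{thm:main} still imposes a strong condition. In a solvable group the module $V$ has finite order in the Dade group, and it has been conjectured that this holds for every nilpotent block; see \cite{Sal08}. The conjecture is known for $p$-solvable groups by work of Puig, and for Klein four defect groups \cite{CEKL}. For $p\geq5$ it is known for blocks arising from the action of a $p$-group on a block of defect zero \cite{Sal09}. We prove it in general, and without assuming nilpotency.

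\begin{theorem}\label{thm:torsion}
Let $b$ be a block of $kG$ with $l(b)=1$. A source of the simple $kGb$-module is an endopermutation module whose class in the Dade group has finite order.
\end{theorem}

\begin{corollary}\label{cor:puig}
For each finite $p$-group $P$, only finitely many interior $P$-algebras occur, up to isomorphism, as source algebras of blocks over $\cO$ with defect group $P$ and one simple module. In particular, Puig's finiteness conjecture holds for nilpotent blocks.
\end{corollary}

The recent work on Donovan's conjecture \cite{OAI} bounds the number of Morita equivalence classes. It does not give Corollary~\ref{cor:puig}, since all nilpotent blocks with defect group $P$ lie in a single such class.

Theorem~\ref{thm:torsion} is deduced from a statement about quasisimple groups.

\begin{proposition}\label{prop:local}
Let $X$ be quasisimple, let $c$ be a block of $kX$ such that $\Aut(X)_c$ is transitive on $\IBr(c)$, and let $S$ be a simple $kXc$-module. If a $p$-group $Q$ acts on $X$ and stabilizes $S$, then the extension of $S$ to $X\rtimes Q$ has an endopermutation source whose class has finite order.
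\end{proposition}

For groups of Lie type we show that the sources of the Bonnaf\'e--Rouquier bimodule have order at most two, even after automorphisms are adjoined. The reason is that the dimensions of the fixed point sets on a Deligne--Lusztig variety are those of a linear representation. This combines the local analysis of Bonnaf\'e, Dat and Rouquier \cite{BDR} with the use of representation spheres in the Dade group by Bouc and Yal\c c\i n \cite{BY}. Field automorphisms are made algebraic by restriction of scalars, as in \cite{Digne,Ruh}. The Clifford reduction follows Berger and Feit \cite{Berger,Feit}. The proof depends on the classification of finite simple groups, and uses the results of \cite{MNS,JZZ} for the groups that are not of generic Lie type.

Section~\ref{sec:prelim} introduces the classes of modules used throughout. Sections~\ref{sec:quasi} and~\ref{sec:torsion} prove Proposition~\ref{prop:local} and Theorem~\ref{thm:torsion}. Section~\ref{sec:basic} shows that the bimodules constructed in \cite{ZZ} have endopermutation sources. Section~\ref{sec:models} realizes fusion-stable torsion classes in solvable extensions, generalizing a theorem of Mazza \cite{Mazza}. Section~\ref{sec:proof} uses such an extension to cancel the source, which proves Theorem~\ref{thm:main}.

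\section{Modules with endopermutation sources}\label{sec:prelim}

\subsection{Notation and closure properties}

Groups are finite, apart from algebraic groups, which are printed in bold. Modules are finitely generated and, unless stated otherwise, defined over $k$. A $(kG,kH)$-bimodule is regarded as a $k[G\times H]$-module. We write $M\mid N$ if $M$ is isomorphic to a direct summand of $N$. A block is \emph{transitive} if its simple modules are conjugate under automorphisms of the group.

Let $P$ be a $p$-group. A $kP$-module $V$ is \emph{endopermutation} if $V\otimes V^*$ is a permutation module. It is \emph{capped} if it has an indecomposable summand with vertex $P$. This summand, the cap, is unique up to isomorphism and has dimension prime to $p$. The classes $[V]$ of capped modules, identified when their caps agree, form the Dade group $\cD(P)$. If $[V]=[W]$, then $V\otimes W^*$ is a permutation module. The torsion subgroup $\cD_t(P)$ is finite, and it is all of $\cD(P)$ when $P$ is cyclic. A class is torsion if and only if its image in $\cD(Q/R)$, under restriction and deflation, is torsion for every section $Q/R\cong C_p\times C_p$ of $P$. See \cite[\S\S28--30]{Thev} and \cite{BT} for these facts.

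Let $\sE$ be the class of modules all of whose indecomposable summands have endopermutation sources. Let $\sT\subseteq\sE$ be the subclass for which these sources have torsion class.

\begin{lemma}\label{lem:closure}
Let $\mathsf C$ be $\sE$ or $\sT$.
\begin{enumerate}
\item $\mathsf C$ is closed under direct sums, summands, duals, tensor products, induction, tensor induction, and pullback along group homomorphisms.
\item A module lies in $\mathsf C$ if its restriction to a subgroup of index prime to $p$ does, or if its pullback along a surjection does.
\item If a $kG$-module $M\in\mathsf C$ is projective over $K\unlhd G$, then the $k[G/K]$-module of coinvariants $M_K$ lies in $\mathsf C$. Hence $M\otimes_{kH}M'\in\mathsf C$ for bimodules $M,M'\in\mathsf C$ with $M$ projective over $kH$.
\item If $M$ is an endopermutation $kP$-module and $M\otimes M$ is a permutation module, then $M\in\sT$.
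\end{enumerate}
\end{lemma}

\begin{proof}
Let $V$ be a capped endopermutation $kQ$-module, where $Q\leq G$. By the Mackey formula, a source of an indecomposable summand of $\Ind_Q^GV$ is conjugate to the cap of a restriction of $V$. Thus $\mathsf C$ consists of the summands of direct sums of such induced modules, with $[V]$ torsion if $\mathsf C=\sT$.

Restriction, inflation, duality, tensor products and tensor induction preserve capped endopermutation modules and torsion classes. With relative projectivity and the Mackey formulas, this gives (i) and the first part of (ii). For tensor induction, note that over a $p$-group a module tensor induced from a sum of induced modules is a sum of modules induced from tensor products of tensor induced modules. The second part of (ii) reduces to $p$-groups. There inflation commutes with taking sources and is injective on Dade groups.

For (iii), let $M$ be indecomposable with vertex $Q$ and source $V$. Then $V$ is projective over $Q\cap K$ and has dimension prime to $p$. So $Q\cap K=1$ and $M_K\mid\Ind_{QK/K}^{G/K}V$. In (iv), a source $V$ of a summand of $M$ is a summand of a restriction of $M$. Hence $V$ is endopermutation and $2[V]=0$.
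\end{proof}

We also need a result of Bouc \cite{Bouc98}. The Brauer functor at a $p$-subgroup $R$ is denoted by $\Br_R$. On $p$-permutation modules it commutes with duals and tensor products.

\begin{lemma}\label{lem:bouc}
Let $C$ be a bounded complex of $p$-permutation $kG$-modules. If $\Br_R(C)$ has cohomology only in degree $0$ for every $p$-subgroup $R$, then $C$ is homotopy equivalent to a $p$-permutation module in degree $0$.
\end{lemma}

\subsection{Clifford theory}\label{sec:clifford}

If a $p$-group $Q$ acts on $N$ and stabilizes a simple $kN$-module $S$, then $S$ extends uniquely to $N\rtimes Q$. The kernel of $Q\to\Aut(N)$ acts trivially on the extension.

\begin{definition}
The simple module $S$ is \emph{admissible} if this extension lies in $\sT$ for every such $Q$.
\end{definition}

In that case every extension of $S$ to a group $G$ with $N\unlhd G$ lies in $\sT$. Indeed, for a Sylow $p$-subgroup $P$ of $G$ we can pull back along $N\rtimes P\to G$ and apply Lemma~\ref{lem:closure}(ii).

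\begin{lemma}\label{lem:admissible}
\begin{enumerate}
\item Simple modules of solvable groups are admissible.
\item Let $E$ be a central product of quasisimple groups $X_1,\dots,X_n$, and let $S=S_1\otimes\dots\otimes S_n$ be a simple $kE$-module. If all $S_i$ are admissible, then so is $S$. If the block of $S$ is transitive, then so are the blocks of the $S_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $S$ be a simple module of a solvable group. A source $V$ of $S$ is endopermutation by a theorem of Puig \cite[Theorem~30.5]{Thev}. By \cite{Berger}, the tensor powers of $S$ have only finitely many indecomposable summands up to isomorphism. So the powers $V^{\otimes j}$ have only finitely many caps, and $[V]$ is torsion. Apply this to the extensions of $S$.

(ii) An action of $Q$ on $E$ lifts to the direct product of the $X_i$. The extension of $S$ is a tensor product, over the $Q$-orbits of factors, of modules tensor induced from extensions of the $S_i$. This proves the first assertion.

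For the second (compare \cite[Lemma~2.5]{JZZ}), let $S_1'$ be a simple module in the block of $S_1$. Some automorphism of $E$ takes $S$ to $S_1'\otimes S_2\otimes\dots\otimes S_n$. The multiset of isomorphism types of the pairs $(X_i,S_i)$ is therefore unchanged when $S_1$ is replaced by $S_1'$. Hence $(X_1,S_1)\cong(X_1,S_1')$.
\end{proof}

Let $N\unlhd G$ and let $S$ be a simple $kG$-module. Choose a simple constituent $S_0$ of $\Res_NS$, with representation $\rho$ and stabilizer $I$. Let $\widehat I$ be the group of pairs $(g,\phi)\in I\times\mathrm{GL}(S_0)$ such that $(\det\phi)^{|N|}=1$ and $\phi\rho(n)\phi^{-1}=\rho(gng^{-1})$ for all $n\in N$. It is a finite central $p'$-extension of $I$, and it contains $N$ via $n\mapsto(n,\rho(n))$. The preimage of $Z(G)$ is central in $\widehat I$. The second coordinate extends $S_0$ to a module $\widehat S_0$, and
\begin{equation}\label{eq:clifford}
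S\cong\Ind_I^G(\widehat S_0\otimes S')
\end{equation}
for a simple $k[\widehat I/N]$-module $S'$. Lemmas~\ref{lem:closure} and~\ref{lem:admissible}(i) give the following.

\begin{lemma}\label{lem:clifford}
If $S_0$ is admissible and $S'\in\sT$, then $S\in\sT$. The condition on $S'$ holds whenever $G/N$ is solvable.
\end{lemma}

\section{Blocks of quasisimple groups}\label{sec:quasi}

Proposition~\ref{prop:local} says that simple modules in transitive blocks of quasisimple groups are admissible. We first treat blocks of defect zero, and then the isolated and nonisolated blocks of groups of Lie type.

\subsection{Blocks of defect zero}

The main theorem of \cite{CEKL} states that a block with Klein four defect group $P$ has source algebra $kP$, $kA_4$, or the principal block of $kA_5$. In particular, the simple module of a nilpotent block with this defect group has trivial source.

\begin{lemma}\label{lem:zero}
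Let $X$ be quasisimple with $p\nmid|Z(X)|$, and let $S$ be a projective simple $kX$-module. Then $S$ is admissible if $\Out(X)$ has cyclic Sylow $p$-subgroups, if $p=2$, or if $S$ is self-dual.
\end{lemma}

\begin{proof}
Let $Q\leq\Aut(X)$ be a $p$-group stabilizing $S$, and let $c$ be the block of $S$. Since $\End_k(S)=kXc$ is a summand of the permutation module $kX$, the extension $\widehat S$ is endopermutation over every $p$-subgroup of $X\rtimes Q$. If $S$ is self-dual, then so is $\widehat S$, and Lemma~\ref{lem:closure}(iv) applies.

In general, let $P$ be a vertex of $\widehat S$ and $V$ a source. Then $[V]$ is the class of the $P$-algebra $kXc$, and $\Br_P(c)\neq0$. As $c$ has defect zero, an element of $P$ that induces an inner automorphism of $X$ centralizes $X$. Thus $V$ is inflated from a $p$-subgroup of $\Out(X)$. This settles the first case.

Let $p=2$, and let $P_1/R$ be a Klein four section of $P$. The Brauer quotient $kC_X(R)\Br_R(c)$ is a matrix algebra, and it represents the image of $[V]$ in $\cD(P_1/R)$. So $\Br_R(c)$ is a nilpotent block of $C_X(R)\rtimes P_1/R$ with defect group $P_1/R$, and this image is the class of its source. It is trivial by \cite{CEKL}. Hence $[V]$ is torsion.
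\end{proof}

\subsection{Isolated blocks}

From here to the end of Section~\ref{sec:nonisolated}, $\bG$ is a simple simply connected group in characteristic $r\neq p$, and $F$ is a Steinberg endomorphism with $\bG^F$ quasisimple. We use the notation of \cite{GM}. Each block of $\bG^F$ belongs to the idempotent $e_s^{\bG^F}$ of a semisimple $p'$-element $s\in\bG^{*F}$. It is \emph{isolated} if $C^\circ_{\bG^*}(s)$ lies in no proper Levi subgroup. We write $a$ for Lusztig's $a$-function on the irreducible characters of a Weyl group.

\begin{lemma}\label{lem:cells}
Let $W_I$ be a proper parabolic subgroup of a Weyl group $W$, let $E\in\Irr(W_I)$, and let $E'$ be a constituent of $\Ind_{W_I}^WE$. Then $a(E')\geq a(E)$ and $a(E'\otimes\sgn)\geq a(E\otimes\sgn)$, and at least one of these inequalities is strict.
\end{lemma}

\begin{proof}
We use standard properties of Kazhdan--Lusztig cells \cite{BV,Lus03}. The two-sided cell of $E'$ lies below the cell of $W$ containing the cell of $E$. Hence $a(E')\geq a(E)$, and in the case of equality the cell of $E'$ contains that of $E$. The same holds after tensoring with $\sgn$, which multiplies cells by the longest elements $w_0$ and $w_I$.

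Suppose that both equalities hold, and take $x$ in the cell of $E$. Then $xw_0$ and $xw_I$ lie in one two-sided cell of $W$. Lengths add in the product $xw_0=(xw_I)(w_Iw_0)$, so $xw_0\leq_Rxw_I$. The two elements therefore lie in one right cell and have the same left descent set. But a simple reflection outside $I$ is a left descent of $xw_0$ and not of $xw_I$.
\end{proof}

Transitive blocks of these groups are analysed in \cite{MNS,JZZ}. We give a direct proof of the statement we need. Its second step adapts an argument of Geck and Hiss \cite{GH}.

\begin{proposition}\label{prop:isolated}
A transitive isolated block $b$ of $\bG^F$ has defect zero.
\end{proposition}

\begin{proof}
Suppose that $b$ has positive defect. It is not the principal block, since otherwise its only simple module would be trivial and $\bG^F$ would be $p$-nilpotent.

\proofstep{Step 1. Induction from a proper Levi subgroup.}
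We claim that there are a proper $F$-stable Levi subgroup $\bL$ and $\lambda\in\cE(\bL^F,s)$ such that all constituents of $R_\bL^\bG(\lambda)$ lie in $b$.

Let $F$ be a Frobenius endomorphism. By \cite[Theorem~A]{KM} there is a pair $(\bL,\lambda)$ with this property, possibly with $\bL=\bG$, such that the unipotent characters of $C^\circ_{\bL^*}(s)^F$ corresponding to $\lambda$ have quasi-central $p$-defect. Suppose that $\bL=\bG$. As $\bG^*$ is adjoint and $s$ is isolated, $C^\circ_{\bG^*}(s)$ is semisimple with centre $\langle s\rangle$, which is a $p'$-group. So these unipotent characters have defect zero. The component group of $C_{\bG^*}(s)$ is also a $p'$-group. The degree formula for the Jordan decomposition then shows that $\lambda$ has defect zero, a contradiction.

For the Suzuki and Ree groups we use the known blocks \cite{Burk,Ward,Hiss,Malle,Him}. The nonprincipal isolated blocks of positive defect are of two kinds. The first kind has $s$ of order $2$ in ${}^2G_2$ or of order $3$ in ${}^2F_4$, and contains all constituents of some Deligne--Lusztig character. The second kind is a unipotent block of ${}^2F_4$ containing the Harish-Chandra series of a cuspidal character of ${}^2B_2$. The claim holds for both.

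\proofstep{Step 2. An invariant of the block.}
Let $W_s$ be the Weyl group of $C^\circ_{\bG^*}(s)$, and let $N_\bG$ be the number of positive roots of $\bG$. Lusztig attaches to each $\chi\in\cE(\bG^F,s)$ a family $\mathfrak F\subseteq\Irr(W_s)$, unique up to diagram automorphisms; see \cite[Chapter~4]{Lus84} and \cite{GM}. The uniform projection of $\chi$ is a combination of the almost characters $R_E$ with $E\in\mathfrak F$, and each such $R_E$ involves only characters attached to $\mathfrak F$. The degree polynomial of $\chi$ has valuation $a(\mathfrak F)$ and degree $N_\bG-a(\mathfrak F\otimes\sgn)$. Hence the pair
\[
\mathbf a(\chi)=\bigl(a(\mathfrak F),\,a(\mathfrak F\otimes\sgn)\bigr)
\]
is invariant under automorphisms of $\bG^F$. We show that it is constant on $\cE(\bG^F,s)\cap\Irr(b)$.

Let $\cU$ be the span of the Deligne--Lusztig characters $R_\bT^\bG(\theta)$ in the series $s$. Let $d^1$ be multiplication by the characteristic function of the $p$-regular elements, and let $\mathrm{pr}$ be the projection onto the span of $\cE(\bG^F,s)$. Both operators commute with the projection onto $b$. We have
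\[
d^1R_\bT^\bG(\theta)=|\bT^F|_p^{-1}\sum_\eta R_\bT^\bG(\theta\eta),
\]
where $\eta$ runs over the characters of $\bT^F$ of $p$-power order. So $bR_\bT^\bG(\theta)$ is zero or an eigenvector of $\mathrm{pr}\circ d^1$ with eigenvalue $|\bT^F|_p^{-1}$. Therefore $d^1$ is injective on $b\,\cU$. It maps the $\Aut(\bG^F)_b$-fixed vectors to multiples of $\sum_{\varphi\in\IBr(b)}\varphi$, because $b$ is transitive. These fixed vectors thus form a space of dimension at most one.

For $\chi\in\cE(\bG^F,s)\cap\Irr(b)$, let $\Sigma$ be the sum of its $\Aut(\bG^F)_b$-orbit and $f$ the uniform projection of $\Sigma$. Then $f(1)=\Sigma(1)\neq0$ and $\langle bf,\Sigma\rangle=\langle f,f\rangle>0$. So $bf$ is a nonzero fixed vector, and all its constituents have invariant $\mathbf a(\chi)$. Since these vectors are proportional as $\chi$ varies, $\mathbf a(\chi)$ is a constant $(a_1,a_2)$.

\proofstep{Step 3. Comparison of degree polynomials.}
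As $s$ is isolated, the Weyl group $W_I$ of $C^\circ_{\bL^*}(s)$ is a proper parabolic subgroup of $W_s$. Lusztig induction commutes with uniform projection. So the uniform projection of $R_\bL^\bG(\lambda)$ is a nonzero combination of almost characters $R_{E'}$, where $E'$ occurs in $\Ind_{W_I}^{W_s}E$ for some $E$ in the family of $\lambda$. One such $E'$ lies in the family of a constituent of $R_\bL^\bG(\lambda)$. By Steps~1 and~2, $a(E')=a_1$ and $a(E'\otimes\sgn)=a_2$.

The degree polynomial of $R_\bL^\bG(\lambda)$ is that of $\lambda$ multiplied by a polynomial of valuation $0$ and degree $N_\bG-N_\bL$. It therefore has valuation $a(E)$ and degree $N_\bG-a(E\otimes\sgn)$. It is also a combination of polynomials of valuation $a_1$ and degree $N_\bG-a_2$. Hence $a(E)\geq a_1$ and $a(E\otimes\sgn)\geq a_2$. This contradicts Lemma~\ref{lem:cells}.
\end{proof}

\subsection{Deligne--Lusztig bimodules}

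Let $\bH$ be a connected reductive group in characteristic $r$ with Steinberg endomorphism $F$. Let $\bL$ be an $F$-stable Levi complement of a parabolic subgroup $\bU\bL$. Let $s\in\bL^{*F}$ be a semisimple $p'$-element, and put $e=e_s^{\bL^F}$. Consider the variety
\[
\bY_\bU^\bH=\{g\bU\in\bH/\bU:g^{-1}F(g)\in\bU F(\bU)\}.
\]
The series $e$ is \emph{$(\bH,\bL)$-regular} if $C^\circ_{\bH^*}(s)\leq\bL^*$. In that case $H_c^i(\bY_\bU^\bH,k)e=0$ for $i\neq\dim\bY_\bU^\bH$. If $C_{\bH^*}(s)\leq\bL^*$, the remaining cohomology group induces a Morita equivalence between $k\bH^Fe_s^{\bH^F}$ and $k\bL^Fe$ \cite[\S11]{BR}. This bimodule does not depend on $\bU$ \cite[Theorem~1.3]{BDR}.

Assume that $C_{\bH^*}(s)\leq\bL^*$. Let a $p$-group $Q$ act on $\bH$ by algebraic automorphisms commuting with $F$, and put $\widehat\bH=\bH\rtimes Q$ and $\Gamma=\bH^F\rtimes Q$. Suppose that $A\leq\Gamma$ normalizes $\bU$, $\bL$ and $e$, with $\Gamma=\bH^FA$ and $A\cap\bH^F=\bL^F$. Then $\Gamma\times A$ acts on $\bY=\bY_\bU^{\widehat\bH}$. Put
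\[
M=H_c^{\dim\bY}(\bY,k)e.
\]
As a $(k\bH^F,kA)$-bimodule, $M$ is obtained from the Morita bimodule by applying $-\otimes_{k\bL^F}kA$ \cite[\S3.A]{BDR}.

\begin{proposition}\label{prop:DL}
The $k[\Gamma\times A]$-module $M$ lies in $\sT$.
\end{proposition}

\begin{proof}
Let $C$ be the $e$-part of Rickard's complex of $\bY$. It is a bounded complex of $p$-permutation $k[\Gamma\times A]$-modules whose only cohomology is $M$. We use three results of \cite{BDR}, valid for disconnected groups.
\begin{enumerate}
\item The Brauer functor takes Rickard's complex of $\bY$ to that of the fixed point variety. A $p$-subgroup with a fixed point on $\bY$ is conjugate to a diagonal subgroup $\Delta R$ with $R\leq A$ (\S\S2 and~3.A).
\item For a $p$-subgroup $R\leq A$, the variety $\bY^{\Delta R}$ is a disjoint union of copies of the Deligne--Lusztig variety of $C^\circ_\bH(R)$ with respect to $C_\bU(R)$ (\S3.A).
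\item The idempotent $\Br_R(e)$ is a sum of series idempotents of $C_\bL^\circ(R)^F$, all of which are $(C^\circ_\bH(R),C^\circ_\bL(R))$-regular (Proposition~4.11 and Theorem~4.14).
\end{enumerate}
Consequently $\Br_{\Delta R}(C)$ has cohomology only in degree $d(R)=\dim\bY^{\Delta R}$, and the Brauer quotients at $p$-subgroups not conjugate to any $\Delta R$ vanish. Apply Lemma~\ref{lem:bouc} to $C\otimes C^*$. It shows that $M\otimes M^*$ is a $p$-permutation module, projective relative to $\Delta P$, where $P$ is a Sylow $p$-subgroup of $A$. Since $M\mid M\otimes M^*\otimes M$, the module $M$ is also projective relative to $\Delta P$. Its restriction to $\Delta P$ is endopermutation.

The point $\bU\in\bY$ is fixed by $\Delta P$. Let $T$ be the tangent space there. The variety $\bY$ is smooth, the fixed point sets are equidimensional, and $p\neq r$. Hence $d(R)=\dim T^R$ for $R\leq P$. Lift $T$ to a complex representation $W$ of $P$, so that $\dim_{\mathbb C}W^R=d(R)$.

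Let $B$ be the reduced cellular chain complex over $k$ of the one-point compactification of $W$, with a $P$-equivariant cell structure. It is a bounded complex of permutation modules. The complex $\Br_R(B)$ computes the reduced homology of a sphere of dimension $2d(R)$, so its cohomology is $k$ in degree $-2d(R)$. Thus every Brauer quotient of $\Res_{\Delta P}(C\otimes C)\otimes B$ has cohomology only in degree $0$. By Lemma~\ref{lem:bouc}, $\Res_{\Delta P}(M\otimes M)$ is a permutation module. Lemma~\ref{lem:closure}(iv) and (i) now give $M\in\sT$.
\end{proof}

\subsection{Nonisolated blocks}\label{sec:nonisolated}

\begin{proposition}\label{prop:nonisolated}
Let $S$ be a simple module in a transitive nonisolated block $b$ of $\bG^F$. Suppose that Proposition~\ref{prop:local} holds for all $X$ with $|X/Z(X)|<|\bG^F/Z(\bG^F)|$. Then $S$ is admissible.
\end{proposition}

\begin{proof}
We construct the data of Proposition~\ref{prop:DL} and apply the hypothesis to the components of a Levi subgroup.

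\proofstep{Step 1. Algebraic automorphisms.}
Let $F_0$ be the standard Frobenius endomorphism over $\F_r$, or the exceptional isogeny if $\bG$ has one. Let $\Theta$ be the group of algebraic graph automorphisms. Write $F=F_0^m\delta$ with $\delta\in\Theta$. For the standard maximal torus $\bT_0$, the central product $\widetilde\bG=(\bG\times\bT_0)/Z(\bG)$ gives a regular embedding on which $F_0$ and $\Theta$ act. The group $\Aut(\bG^F)$ is generated by the actions of $\widetilde\bG^F$, $F_0$ and $C_\Theta(\delta)$.

On $\bH=\widetilde\bG^m$ define
\[
\tau(g_1,\dots,g_m)=(g_2,\dots,g_m,\delta(g_1)),\qquad F'=F_0\tau.
\]
The first projection identifies $\bH^{F'}$ with $\widetilde\bG^F$, compatibly with Lusztig series, and $\tau$ acts on this group as $F_0^{-1}$. Let $\cA$ be the finite group of algebraic automorphisms of $\bH$ generated by $\tau$, $C_\Theta(\delta)$, and conjugation by $\bH^{F'}$. It commutes with $F'$ and maps onto $\Aut(\bG^F)$. An element of $\cA$ that normalizes one simple factor of $[\bH,\bH]$ normalizes all of them. It is then a conjugation by $\bH^{F'}$ composed with an element of $C_\Theta(\delta)$.

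From now on write $F$ for $F'$. It suffices to consider $p$-subgroups $Q\leq\cA$ stabilizing $S$. Put $\Gamma=\bH^F\rtimes Q$.

\proofstep{Step 2. Passage to connected centre.}
The simple $k\bH^F$-modules over $S$ form one orbit under the $p'$-group $\Lambda=\Hom(\bH^F/\bG^F,k^\times)$. So $Q$ stabilizes one of them, say $\widetilde S$. Its restriction to $\bG^F$ is multiplicity free \cite[Theorem~1.7.15]{GM}. Hence the extension of $S$ to $\bG^F\rtimes Q$ is a summand of the restriction of the extension of $\widetilde S$ to $\Gamma$. It is enough to show that the latter lies in $\sT$.

Let $\widetilde b$ be the block of $\widetilde S$, and let $s\in\bH^{*F}$ be its label. As $b$ is transitive, the simple modules in $\widetilde b$ are conjugate under $\Lambda\rtimes\cA$. The group $C_{\bH^*}(s)$ is connected. Let $\bL^*$ be the smallest Levi subgroup containing it, let $\bL<\bH$ be dual to $\bL^*$, and put $e=e_s^{\bL^F}$.

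By duality, the series $e_s^{\bH^F}$ determines the pair $(\bL,e)$ up to $\bH^F$-conjugacy. The stabilizer of the pair in $\bH^F$ is $\bL^F$, since $C_{\bH^*}(s)\leq\bL^*$. Therefore the stabilizer $A$ of $(\bL,e)$ in $\Gamma$ satisfies $\Gamma=\bH^FA$ and $A\cap\bH^F=\bL^F$.

\proofstep{Step 3. An $A$-stable parabolic subgroup.}
The $p$-group $\bar A=A/\bL^F$ acts on the real span $V$ of the cocharacters of $Z(\bL)$. We claim that no root outside $\bL$ vanishes on $V^{\bar A}$. A generic $\bar A$-fixed cocharacter then defines an $A$-stable parabolic subgroup with Levi complement $\bL$.

Suppose first that every element of $A$ normalizing the simple factors acts as conjugation by an element of $\bH^F$. That element stabilizes $(\bL,e)$, so it lies in $\bL^F$ and acts trivially on $V$. Thus $\bar A$ acts on $V$ through a group that permutes the simple factors freely. Given a root $\beta$ outside $\bL$, choose $v\in V$ in the factor of $\beta$ with $\beta(v)\neq0$. The orbit sum of $v$ is fixed and is not annihilated by $\beta$.

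Otherwise $\Theta$ contains an element of order $p$. Then either $p=2$ and $\bG$ has type $A$, $D$ or $E_6$, or $p=3$ and $\bG$ has type $D_4$. The simple factors of $\bL^*$ have type $A$ or, when $p=2$, type $D$. In such groups isolated $p'$-elements are central. Since $s$ is isolated in $\bL^*$, we get $C_{\bH^*}(s)=\bL^*$.

Let $\bT\leq\bL$ be an $F$-stable maximal torus. Then $s$ defines a character $\theta$ of $p'$-order of the cocharacter lattice $Y(\bT)$. The coroots in the kernel of $\theta$ are exactly those of $\bL$. Let $\Pi$ be the quotient of $Y(\bT)$ by the coroot lattice of $\bL$. It is torsion free because $[\bL,\bL]$ is simply connected, and $\Pi\otimes\mathbb R\cong V$. The group $\bar A$ acts on $\Pi$, and it fixes $\theta$ because it fixes $e$. Suppose that a root $\beta$ vanishes on $V^{\bar A}$. Then the image of $\beta^\vee$ is orthogonal to $V^{\bar A}$ for an invariant inner product, so the sum of its $\bar A$-translates is zero. Hence $\theta(\beta^\vee)^{|\bar A|}=1$. Thus $\theta(\beta^\vee)=1$, and $\beta$ is a root of $\bL$. This proves the claim.

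\proofstep{Step 4. The induction.}
Let $S_\bL$ be the simple $k\bL^Fe$-module corresponding to $\widetilde S$, and let $b_\bL$ be its block. The Morita correspondence of simple modules is given by $\pm R_\bL^\bH$ and does not depend on the parabolic subgroup. It therefore commutes with every element of $\Lambda\rtimes\cA$ stabilizing $(\bL,e)$. In particular, $S_\bL$ extends to a simple $kA$-module $\widehat S_\bL$.

An element of $\Lambda\rtimes\cA$ stabilizing $\widetilde b$ stabilizes $(\bL,e)$ after composition with an inner automorphism. So the simple modules in $b_\bL$ are conjugate under automorphisms of $\bL^F$ combined with twists by linear characters. Let $E$ be the product of the components of $\bL^F$. Linear characters are trivial on $E$, so the blocks of $E$ covered by $b_\bL$ are transitive. By Lemma~\ref{lem:admissible}(ii) and the hypothesis, their simple modules are admissible. The group $A/E$ is solvable, and Lemma~\ref{lem:clifford} gives $\widehat S_\bL\in\sT$.

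The extension of $\widetilde S$ to $\Gamma$ is $M\otimes_{kA}\widehat S_\bL$, with $M$ as in Proposition~\ref{prop:DL}. It lies in $\sT$ by that proposition and Lemma~\ref{lem:closure}(iii).
\end{proof}

\subsection{The remaining cases}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
We use induction on $|X/Z(X)|$. We may assume that $S$ is nontrivial. Its kernel is then central and depends only on $c$. After factoring it out, we may assume that $c$ is faithful and $p\nmid|Z(X)|$. Let $D$ be a defect group of $c$.

Suppose that $X/Z(X)$ is alternating, sporadic or the Tits group, or that $X$ is an exceptional covering group. For odd $p$ the Sylow $p$-subgroups of $\Out(X)$ are cyclic. So Lemma~\ref{lem:zero} applies for every $p$ if $D=1$. The transitive blocks with $D\neq1$ are classified in \cite[Proposition~2.6, Theorem~2.8 and Proposition~2.11]{MNS}. We use only the following consequence of the classification: either
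\begin{enumerate}
\item $D$ is cyclic and $p\nmid|\Out(X)_c|$, or
\item $p=2$, the block $c$ is nilpotent, and $|D|\cdot|\Out(X)_c|_2\leq4$.
\end{enumerate}
The extension of $S$ factors through $\Gamma=(X\rtimes Q)/O_p(X\rtimes Q)$, and $\Gamma/X$ is a $p$-subgroup of $\Out(X)_c$. In case (i), $\Gamma=X$. By \cite[Proposition~4.1]{JZZ}, $c$ is Morita equivalent to a block with normal defect group through a bimodule in $\sE$. Hence $S\in\sE$, and $S\in\sT$ because its vertices are cyclic. In case (ii), the block of $\Gamma$ covering $c$ is nilpotent with defect group of order at most $4$. Its source is endopermutation. The class is torsion if the defect group is cyclic, and is trivial otherwise by \cite{CEKL}.

In all other cases $X$ is a central quotient of a quasisimple group $\bG^F$, with $\bG$ simple and simply connected. Automorphisms of $X$ lift uniquely to $\bG^F$, so the block $b$ of $\bG^F$ containing $S$ is transitive. If $p$ is the defining characteristic, then $c$ has defect zero \cite[Proposition~3.1]{MNS}. Thus $S$ is the Steinberg module, which is self-dual, and Lemma~\ref{lem:zero} applies. If $p\neq r$ and $b$ is not isolated, apply Proposition~\ref{prop:nonisolated}.

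If $b$ is isolated, it has defect zero by Proposition~\ref{prop:isolated}. In particular $p\nmid|Z(\bG^F)|$, so there is no outer diagonal automorphism of order $p$. By Lemma~\ref{lem:zero}, we may assume that $p$ is odd and that $\Out(X)$ has noncyclic Sylow $p$-subgroups. Then $p=3$ and $\bG^F$ has type $D_4$. If $s\neq1$, then $C^\circ_{\bG^*}(s)$ has type $A_1^4$. Its unipotent degrees are powers of $r$ and its order is divisible by $3$, so $\cE(\bG^F,s)$ contains no character of defect zero. Hence $S$ is the reduction of a unipotent character. Such characters of classical groups are rational \cite{Lus02}. So $S$ is self-dual, and Lemma~\ref{lem:zero} completes the proof.
\end{proof}

\section{Proof of Theorem~\ref*{thm:torsion}}\label{sec:torsion}

\begin{proof}
Let $S$ be the simple $kGb$-module. We show that $S\in\sT$ by induction on $|G:Z(G)|$, the abelian case being clear. If $G$ is nonabelian, its generalized Fitting subgroup is not central. So we can choose a noncentral $N\unlhd G$ that is either the Fitting subgroup or the product of the components. Use the notation of \eqref{eq:clifford}.

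In the first case, $S_0$ is admissible by Lemma~\ref{lem:admissible}(i). In the second case, every simple module in the block of $S_0$ lies under $S$, so that block is transitive. Then $S_0$ is admissible by Lemma~\ref{lem:admissible}(ii) and Proposition~\ref{prop:local}.

Consider the $k[\widehat I/N]$-modules on which the kernel of $\widehat I\to I$ acts as it does on $S'$. On these, the functor $\Ind_I^G(\widehat S_0\otimes-)$ is exact and fully faithful, and it preserves simple modules. A simple module having a nonsplit extension with $S'$, in either order, is therefore sent into $b$, and so is isomorphic to $S'$. Thus $S'$ is the only simple module in its block. The centre of $\widehat I/N$ has index at most $|I:NZ(G)|<|G:Z(G)|$. By induction $S'\in\sT$, and Lemma~\ref{lem:clifford} gives $S\in\sT$.
\end{proof}

\section{Basic Morita equivalences}\label{sec:basic}

A Morita equivalence between blocks is \emph{basic} if its bimodule lies in $\sE$. By Lemma~\ref{lem:closure}, this defines an equivalence relation. We show that the equivalences constructed in \cite{ZZ} are basic. As in that paper, we take $\cO$ sufficiently large of characteristic zero. A lattice is said to lie in $\sE$ if its reduction over $k$ does.

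Let $c$ be a block of a quasisimple group $X$ with defect group $D$. Put $N=N_X(D)$ and $\cA_D=\Aut(X)_{D,c}$, and let $I_D\leq\cA_D$ be the image of $N$. A \emph{datum} in the sense of \cite[Definition~2.1]{ZZ} includes a Morita bimodule $U$ between $c$ and its Brauer correspondent. It also includes semilinear maps $T_a$ on $U$ for $a\in\cA_D$. These multiply according to a cocycle of $\cA_D/I_D$ with values in a finite $p'$-group $\mu$ of scalars, and $I_D$ acts by conjugation. Thus $U$ is a module for $(X\times N)\rtimes\widehat\cA_D$, where $\widehat\cA_D$ is the central extension defined by the cocycle. We call the datum \emph{basic} if this module lies in $\sE$.

\begin{lemma}\label{lem:datum}
For a transitive block $c$, the datum constructed in the proof of \cite[Proposition~1.3]{ZZ} is basic.
\end{lemma}

\begin{proof}
That proof pulls a datum back from the quotient by the kernel of $c$, so we may assume that $c$ is faithful. There are then two constructions.

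In \cite[Lemma~3.3]{ZZ}, the index $|\cA_D:I_D|$ is prime to $p$. The bimodule $U$ comes from an isomorphism of source algebras $iAi\cong\End_\cO(V_s)\otimes i_0A_0i_0$, with $V_s$ an endopermutation $\cO D$-lattice. So $U\mid\Ind_{\Delta D}^{X\times N}V_s$. The subgroup $(X\times N)\rtimes I_D$ has index prime to $p$ and acts on $U$ through a quotient of $X\times N$. Lemma~\ref{lem:closure}(i) and (ii) apply.

In \cite[Lemma~3.2]{ZZ}, $\mu=1$ and $c$ is covered by a nilpotent block $f$ of a group $Y$. The abelian $p'$-group $\mathcal F=\Hom(Y/X,\cO^\times)$ and the group $\cA_D$ act on $\cO Y$. Let $J_D$ be the stabilizer of $f$ in $\mathcal F\rtimes\cA_D$. The construction has three stages.

First, the extension theorem for nilpotent blocks gives a graded basic Morita bimodule $W_f$ for a group $T\geq X\rtimes J_D$ and its subgroup $N_T(D)$. Its identity component $V_f$ is a summand of the pullback of $W_f$ along
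\[
(X\times N)\rtimes J_D\longrightarrow T\times N_T(D),\qquad((x,n),j)\longmapsto(xj,nj).
\]
Second, $V_f$ is induced to a module $V$ for $(X\times N)\rtimes(\mathcal F\rtimes\cA_D)$. Third, $U$ is defined as $p_1(V\otimes\cO\mathcal F)p_1^{(0)}$, where $p_1$ and $p_1^{(0)}$ average over $\mathcal F$. The map $v\mapsto v\otimes\sum_{\chi\in\mathcal F}\chi$ identifies $V^{\mathcal F}$ with $U$, equivariantly for $(X\times N)\rtimes\cA_D$. As $\mathcal F$ is a $p'$-group, $V^{\mathcal F}$ is a summand of $V$. All three stages preserve $\sE$.
\end{proof}

\begin{lemma}\label{lem:component}
The Morita equivalence of \cite[Proposition~2.3]{ZZ} is basic if the datum used is basic.
\end{lemma}

\begin{proof}
In that proposition, $L\unlhd G$ is the product of the $n$ conjugates of a component $X$. It is the quotient of $Y=X^n$ by a central subgroup $K$. Let $N_L$ and $N_Y$ be the normalizers of the defect groups in $L$ and $Y$. The new group $\widehat M$ is a central extension by $\mu$ of the normalizer in $G$ of the defect group in $L$.

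The module $U^{\otimes n}$ for the wreath product $((X\times N)\rtimes\widehat\cA_D)\wr S_n$ is tensor induced, so it lies in $\sE$. The subgroup $\mu^n$ acts through the product map $\mu^n\to\mu$. The action of $(Y\times N_Y)\rtimes\widehat M$ used in \cite{ZZ} is pulled back from the resulting quotient of the wreath product, so it also lies in $\sE$.

The module $U^{\otimes n}$ is projective over $K\times1$. Its module of coinvariants $V$ therefore lies in $\sE$, by Lemma~\ref{lem:closure}(iii). The action on $V$ factors through the group
\[
\Delta=\{(g,m)\in G\times\widehat M:g\text{ and }m\text{ have the same image in }G/L\},
\]
which is a quotient of $(L\times N_L)\rtimes\widehat M$. The Morita bimodule is a block summand of $\Ind_\Delta^{G\times\widehat M}V$, and so lies in $\sE$.
\end{proof}

\begin{proposition}\label{prop:basic}
Every block with one simple module is basically Morita equivalent to a block of a solvable group $H$ with $O_{p'}(H)\leq Z(H)$.
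\end{proposition}

\begin{proof}
In the basic Morita equivalence class, choose a block $f$ of a group $H$ with $m(H)=|H:O_{p'}(Z(H))|$ minimal. The argument in \cite[\S4]{ZZ} uses three equivalences: Fong--Reynolds reduction, K\"ulshammer--Puig reduction, and \cite[Proposition~2.3]{ZZ}. It shows that if none of them decreases $m(H)$, then $O_{p'}(H)$ is central, $H$ has no components, and $H$ is solvable. The first equivalence is splendid. The second is basic by \cite[Corollary~3.15]{PZ}. The third is basic by Lemmas~\ref{lem:datum} and~\ref{lem:component}. So none of them decreases $m(H)$.
\end{proof}

\section{Realization of stable torsion classes}\label{sec:models}

Let $H$ be a finite group with Sylow $p$-subgroup $P$. A class in $\cD(P)$ is \emph{$H$-stable} if conjugation by $g$ matches its restrictions to $R$ and ${}^gR$ whenever $g\in H$ and $R,{}^gR\leq P$.

A \emph{model} for $H$ consists of a surjection $\widetilde H\to H$ with solvable $p'$-kernel $K$, and a $k\widetilde H$-module $W$ whose restriction to $K$ is simple. The group $P$ lifts to $\widetilde H$, uniquely up to $K$-conjugacy. The algebra $\End_k(W)$ is a direct factor of $kK$, and $p\nmid\dim W$. So $\Res_PW$ is a capped endopermutation module, and its class is $H$-stable. Let $\cR(H)\subseteq\cD(P)$ be the set of classes obtained in this way.

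\begin{proposition}\label{prop:models}
Every $H$-stable element of $\cD_t(P)$ lies in $\cR(H)$.
\end{proposition}

\begin{proof}
The case $H=P$ is treated by Mazza \cite{Mazza}, whose use of extraspecial groups we follow.

\proofstep{Step 1. Constructions of models.}
Models can be pulled back along homomorphisms, dualized, and tensored over fibre products. Hence $\cR(H)$ is a subgroup. Let $(\widetilde A,W)$ be a model for a subgroup $A$ of index $n$ in $H$. Pull back $(\widetilde A\wr S_n,W^{\otimes n})$ along the standard map $H\to A\wr S_n$. This gives the \emph{tensor induced} model for $H$. Its class on a $p$-subgroup $R$ is
\begin{equation}\label{eq:mackey}
\sum_{g\in R\backslash H/A}\Ten_{R\cap{}^gA}^R[{}^gW].
\end{equation}

Let $q\neq p$ be an odd prime, $U$ a symplectic space over $\F_q$, and $A\leq\mathrm{Sp}(U)$. Then $A$ acts on the Heisenberg group $U\times\F_q$. It stabilizes the simple module $W$ with a given nontrivial central character. By Section~\ref{sec:clifford}, $W$ gives a model for $A$. Here $\End_k(W)$ is the permutation module on $U$. If a $p$-subgroup acts freely on $U\setminus\{0\}$, then $W$ restricts to an endotrivial module of dimension $|U|^{1/2}$.

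\proofstep{Step 2. Odd primes.}
Take $q$ to be a primitive root modulo $p$. Put $U=\F_{q^{p-1}}$ and $\bar x=x^{q^{(p-1)/2}}$. Use the form $\mathrm{Tr}(\iota x\bar y)$, where $\bar\iota=-\iota\neq0$. The $p$th roots of unity act symplectically and freely. Choose $\lambda$ with $\lambda\bar\lambda=\iota^{q-1}$. Then $x\mapsto\lambda x^q$ is symplectic, and its $(p-1)$th power is $\pm1$. These maps generate an extension of $C_p\rtimes\Aut(C_p)$ by a group of order at most $2$. We obtain a model for $C_p\rtimes\Aut(C_p)$ of dimension $q^{(p-1)/2}\equiv-1\pmod p$. Its class is the nonzero element of $\cD(C_p)\cong\Z/2$.

For a nontrivial cyclic $C\leq P$, let $\epsilon_C:\cD(P)\to\cD(C/\Phi(C))\cong\Z/2$ be restriction followed by deflation. The maps $\epsilon_C$ are jointly injective on $\cD_t(P)$ \cite{BT,CT05}. Let $A=C\rtimes S$, where $S$ is a Sylow $2$-subgroup of $N_H(C)$. Pull the above model back to $A$ through its action on $C/\Phi(C)$, and tensor induce it to $H$. Let $w_C\in\cR(H)$ be the resulting class. It is torsion by \eqref{eq:mackey}.

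We compute $\epsilon_{C'}(w_C)$ from \eqref{eq:mackey} with $R=C'$. A term tensor induced from a proper subgroup of $C'$ has trivial deflation to $C'/\Phi(C')$. A term with $C'<{}^gC$ is trivial because $C'$ acts trivially. The remaining terms have $C'={}^gC$, and each contributes $1$. If such terms exist, their number is the odd integer $|N_H(C):A|$. Hence $\epsilon_{C'}(w_C)=1$ exactly when $C'$ is $H$-conjugate to $C$.

If $v\in\cD_t(P)$ is $H$-stable, then $\epsilon_C(v)$ depends only on the $H$-class of $C$. So $v$ is the sum of the $w_C$ over the classes with $\epsilon_C(v)=1$.

\proofstep{Step 3. The prime $2$.}
We first show that $\cD_t(P)\subseteq\cR(P)$. By \cite[Theorem~8.2]{Bouc06}, $\cD_t(P)$ is generated, under inflation and tensor induction, by the torsion endotrivial modules of cyclic, generalized quaternion and semidihedral sections. The torsion endotrivial classes of these groups form $\langle\Omega k\rangle$, $\Z/4\oplus\Z/2$ and $\Z/2$, respectively \cite{CT00}.

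Let $R$ be generalized quaternion of order $2^n$. Choose primes $q\equiv-1$ and $q\equiv2^{n-1}-1\pmod{2^n}$. For each of them $R\leq\mathrm{SL}_2(q)$ acts freely on $\F_q^2\setminus\{0\}$, giving an endotrivial model of dimension $q$. Dimension modulo $2^n$ is a homomorphism on the group of endotrivial classes, which has order $8$. Its image has order at least $4$, so its kernel is $\langle\Omega^2k\rangle$. Thus the first model has class $\Omega^{\pm1}k$, and the two models generate the whole group. The cyclic case follows by restriction.

Let $R$ be semidihedral with quaternion maximal subgroup $R_0$, and consider $\Ten_{R_0}^R[\Omega k]$. Its deflation at $Z(R)$ is trivial. Its deflation at a noncentral subgroup of order $2$ lies in $\cD(C_2)=0$. So this torsion class is endotrivial. It is nonzero, since it restricts to $[\Omega^2k]$ on $R_0$. This proves $\cD_t(P)\subseteq\cR(P)$.

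The Burnside ring of $P$ acts on the finite $2$-group $\cD_t(P)$, with $P/R$ acting as $\Ten_R^P\Res_R^P$. After localization at $2$ this ring is local, and the $P$-set $H/P$ is a unit because it has odd cardinality. So $H/P$ acts injectively. Let $v\in\cD_t(P)$ be $H$-stable. By \eqref{eq:mackey}, tensor induction of a model of $v$ from $P$ to $H$ has class $[H/P]\cdot v$. This class therefore lies in $\cR(H)$ and is $H$-stable. The injective map $v\mapsto[H/P]\cdot v$ of the finite set of stable torsion classes to itself is surjective, which completes the proof.
\end{proof}

\section{Proof of Theorem~\ref*{thm:main}}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Splendid Morita equivalences lift from $k$ to $\cO$ \cite[Theorem~5.2]{Rickard}. They exist precisely when the source algebras are isomorphic \cite[Theorem~9.7.4]{Linck}, and they preserve fusion systems. So we may work over $k$.

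By Proposition~\ref{prop:basic}, there are a solvable group $H$ with $Z=O_{p'}(H)$ central, a block $f$ of $kH$, and a $(kGb,kHf)$-Morita bimodule $M\in\sE$. For each $p$-subgroup $R\leq H$, solvability gives $O_{p'}(C_H(R))=Z$. By Fong's theorem \cite[Theorem~10.20]{Nav}, $C_H(R)$ has just one block over each character of $Z$. Hence the defect group $P$ of $f$ is a Sylow $p$-subgroup of $H$, and the fusion system of $f$ is that of $H$.

By Puig's theorem on basic equivalences \cite[\S7]{Puig99}, \cite[Theorem~9.11.2]{Linck}, we may identify $P$ with a defect group of $b$ so that $M$ has vertex $\Delta P$ and an endopermutation source $V$ whose class is $H$-stable.

We claim that $[V]$ is torsion. Let $S'$ be the simple $kHf$-module and put $S=M\otimes_{kH}S'$. Then
\[
S\mid\Ind_P^G(V\otimes\Res_PS').
\]
Every block has a Brauer character of height zero, so $S$ has vertex $P$. A source of $S$ is therefore the cap of $V\otimes V'$, for some indecomposable summand $V'$ of $\Res_PS'$ with vertex $P$. The class $[V']$ is torsion by Lemma~\ref{lem:admissible}(i), and $[V]+[V']$ is torsion by Theorem~\ref{thm:torsion}. The claim follows.

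By Proposition~\ref{prop:models}, there is a model $(\widetilde H,W)$ for $H$ with $[\Res_PW]=[V]$. The group $\widetilde H$ is solvable. Let $K$ be the kernel of $\widetilde H\to H$, and let $e_W$ be the block idempotent of $kK$ belonging to $W$. Inflation followed by $W\otimes-$ is an equivalence from $kH$-modules to $k\widetilde He_W$-modules. It takes $f$ to a block $\widetilde f$. Composing its inverse with $M\otimes_{kH}-$ gives a Morita equivalence between $kGb$ and $k\widetilde H\widetilde f$, with bimodule $M\otimes W^*$. We have
\[
M\otimes W^*\;\big|\;\Ind_{K\rtimes\Delta P}^{G\times\widetilde H}(V\otimes W^*).
\]
The restriction of $V\otimes W^*$ to the Sylow subgroup $\Delta P$ is a permutation module. So $M\otimes W^*$ is a $p$-permutation module, as required.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:puig}]
In the preceding proof, $L=H/Z$ is solvable with $O_{p'}(L)=1$. Thus $O_p(L)$ is self-centralizing, and $|L|$ is bounded in terms of $|P|$. The algebra $kHf$ is a twisted group algebra of $L$, and $H^2(L,k^\times)$ is finite. We may therefore take $H$ from a finite list of central extensions depending only on $P$. For each such $H$, fix one model for each $H$-stable element of the finite group $\cD_t(P)$. Then $\widetilde H$ also belongs to a finite list. These groups have finitely many blocks, and there are finitely many ways to identify their defect groups with $P$.
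\end{proof}

The passage from $H$ to $\widetilde H$ cannot be avoided. For $p=3$, the group $\mathrm{SL}_2(3)$ has a nilpotent block with defect group $C_3$ and source $\Omega k$. A nilpotent block of a solvable group with central $O_{p'}$ has trivial source. So the condition $O_{p'}(H)\leq Z(H)$ in Proposition~\ref{prop:basic} cannot be imposed in Theorem~\ref{thm:main}.

\end{document}
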